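\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{Theor}{Theorem}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title[]{On the Sharp Sobolev Regularity of Singular Solutions\\ to the Monge-Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimension $n\geq 3$, a convex solution of $\lambda\leq \det D^2u\leq \Lambda$ need not be strictly convex, and its Hessian may then fail to lie in $L^{1+\varepsilon}$ for every $\varepsilon>0$. Mooney proved that the Hessian belongs locally to $L\log^\gamma L$ for some small $\gamma>0$, and that this is false for large $\gamma$. We find the threshold: the Hessian is always locally in $L\log^2L$, and no better Orlicz bound holds, even when $\det D^2u=1$. The same exponent governs the Hausdorff gauge of the singular set.
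\end{abstract}

\maketitle

\section{Introduction}

The second derivatives of a convex function are in general only measures. It is a basic question how much better they become when the function is an Alexandrov solution of
\begin{equation}
\label{eq:MA}
0<\lambda\leq \det D^2u\leq \Lambda\qquad \text{in }B_1\subset\R^n.
\end{equation}
Near a point of strict convexity there is a satisfactory answer. Caffarelli \cite{Caf90,Caf91} showed that $u$ is of class $C^{1,\alpha}$ there, De Philippis and Figalli \cite{DF} that $D^2u\in L\log^kL$ for all $k$, and De Philippis, Figalli and Savin \cite{DFS} and Schmidt \cite{Sch} that $D^2u\in L^{1+\varepsilon}$. In the plane this covers every solution; see \cite{LYYZ} for recent work on the best exponent in that case. For $n\geq 3$, however, Pogorelov's example \cite{Pog} shows that the graph of $u$ can contain segments, and all these estimates degenerate near them.

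Such {\it singular solutions} were studied by Mooney. In \cite{M1} he proved that the segments fill a set of zero $\HH^{n-1}$ measure and deduced that $u\in W^{2,1}_{\rm loc}$. He also showed that no $W^{2,1+\varepsilon}$ estimate is possible, and named an $L\log L$ bound as the next goal. In \cite{M2} he obtained $D^2u\in L\log^\gamma L$ for some small $\gamma>0$, by way of a logarithmic improvement of the bound on the singular set, and he constructed a solution for which this integrability fails when $\gamma$ is large. To our knowledge these are the best results available. They leave open the critical value of $\gamma$, and even whether $\gamma=1$ is admissible.

We show here that the critical value is $2$, in every dimension $n\geq3$. The method comes from Figalli's work on center-outward quantile functions \cite[Proof of Theorem 1.1(c)]{Fig18}. To exclude a segment in the graph of a planar potential, he cuts a neighborhood of the segment into dyadic strips and applies in each strip the arithmetic-geometric inequality with an optimized weight, as in \cite{Caf93}. The increments of the transversal derivative telescope, while the equation produces a divergent series. (A related planar result appears in \cite{M3}.) In higher dimension segments do occur, so there is no contradiction to be reached, but the summation can be carried out separately on each line. Let $H(x)$ be the modulus of convexity of $u$ at $x$, defined in \eqref{eq:H} below. We prove that a line through a point where $H=h\ll1$ contributes at least a multiple of $\log^2(1/h)$ to the integral of $1/H$, and that $1/H$ is integrable. These two facts lead to the sharp estimate.

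The {\it singular set} $\Sigma_u$ consists of the midpoints of the nontrivial segments on which $u$ is affine. For solutions of \eqref{eq:MA} this is exactly the set where $u$ is not strictly convex, because a contact set with more than one point has no extreme points inside the domain \cite{Caf90}. To measure it we use
$$
\HH^{n-1,\gamma}(E):=\lim_{\eta\to0}\,\inf\Bigl\{\sum_i r_i^{n-1}|\log r_i|^\gamma\,:\,E\subset\bigcup_iB_{r_i}(x_i),\ r_i<\eta\Bigr\}.
$$

\begin{Theor}\label{main}
Let $n\geq2$, and let $u:B_1\to\R$ be a convex Alexandrov solution of \eqref{eq:MA} with $|u|\leq M$. Then $u\in W^{2,1}(B_{1/2})$ and
\begin{equation}
\label{eq:main}
\int_{B_{1/2}}|D^2u|\,\log^2\bigl(2+|D^2u|\bigr)\,dx\leq C(n,\lambda,\Lambda,M).
\end{equation}
Moreover:
\begin{itemize}
\item[(a)] $\HH^{n-1,2}(\Sigma_u)=0$. For this conclusion the lower bound in \eqref{eq:MA} is enough.
\item[(b)] Let $n\geq3$, and let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing with $\limsup_{t\to\infty}\Phi(t)/\log^2t=\infty$. Then there is a bounded convex solution of $\det D^2u=1$ in $B_1$ such that
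$$
\int_{B_R}|D^2u|\,\Phi\bigl(|D^2u|\bigr)\,dx=\infty\qquad\text{for every }R\in(0,1/2].
$$
\item[(c)] Let $n\geq3$ and $\gamma>2$. Then there is a bounded convex solution of $\det D^2u=1$ in $B_1$ with $\HH^{n-1,\gamma}(\Sigma_u)>0$.
\end{itemize}
\end{Theor}

\begin{rmk}
{\rm
The upper bound in \eqref{eq:MA} is used only to apply \cite{DFS} at points of strict convexity. It cannot be dropped from \eqref{eq:main}, as $|x|^2+|x_n|$ shows. What survives without it are the estimates \eqref{eq:L1} and \eqref{eq:weighted}. The proof does not rely on the theorems of \cite{M1,M2}, so it also gives a short new route to $W^{2,1}$ regularity.
}
\end{rmk}

\begin{rmk}
{\rm
By (b), the weight in \eqref{eq:main} cannot be improved by any unbounded factor. Statements (a) and (c) determine the power of the logarithm for the singular set; we do not address corrections by iterated logarithms there.
}
\end{rmk}

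\section{Proof of Theorem \ref{main}}

For a convex function $u$ we write $\mu_u(E)=|\partial u(E)|$ for its Monge-Amp\`ere measure, so that \eqref{eq:MA} means $\lambda\,dx\leq\mu_u\leq\Lambda\,dx$. The distributional derivatives $\partial_{ij}u$ form a positive semidefinite matrix of measures, with trace $\Delta u$. The density of its absolutely continuous part is denoted by $D^2u$, and $|D^2u|$ is the largest eigenvalue of this matrix. We shall use the following known results.
\begin{itemize}
\item[(F1)] The function $\det D^2u$ is the density of the absolutely continuous part of $\mu_u$ \cite[Section 4]{McC}.
\item[(F2)] For $g\in C(\partial B_1)$ there is a unique convex $u\in C(\overline{B_1})$ with $\mu_u=dx$ in $B_1$ and $u=g$ on $\partial B_1$. If $\underline u\in C(\overline{B_1})$ is convex, $\mu_{\underline u}\geq dx$, and $\underline u\leq g$ on $\partial B_1$, then $\underline u\leq u$ \cite[Chapter 2]{FigBook}.
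\item[(F3)] There are $\varepsilon\in(0,1]$ and $C$, depending only on $n,\lambda,\Lambda$, with the following property. If $\Omega$ is open and convex, $B_1\subset\Omega\subset B_{n^{3/2}}$, and $w\in C(\overline\Omega)$ is convex with $w=0$ on $\partial\Omega$ and $\lambda\,dx\leq\mu_w\leq\Lambda\,dx$, then $\|w\|_{W^{2,1+\varepsilon}(B_{1/2})}\leq C$ (see \cite{DFS,Sch} and \cite[Chapter 4]{FigBook}).
\end{itemize}
We define the second differences and the {\it modulus of convexity} of $u$ by
\begin{equation}
\label{eq:H}
\delta_zu(x):=u(x+z)+u(x-z)-2u(x),\qquad H_\rho(x):=\min_{|z|=\rho}\delta_zu(x).
\end{equation}
As a function of $z$, $\delta_zu(x)$ is even, convex, and zero at the origin. Thus $H_\rho(x)$ is nonnegative, continuous in $x$, and nondecreasing in $\rho$. Also, $x\in\Sigma_u$ if and only if $H_\rho(x)=0$ for some $\rho>0$. Since $y\pm z/2$ is the midpoint of $x\pm z$ and $2y-x$, convexity gives
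\begin{equation}
\label{eq:mid}
\delta_{z/2}u(y)\leq\tfrac12\,\delta_zu(x)+\delta_{y-x}u(y),
\end{equation}
and therefore
\begin{equation}
\label{eq:midH}
H_{\rho/2}(y)\leq\tfrac12\,H_\rho(x)+\delta_{y-x}u(y).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Set $L:=16M+1$, so that $u$ is $L$-Lipschitz in $B_{7/8}$, and fix $0<\rho\leq\rho_0:=1/(20n)$. We write $c_n,C_n$ for positive dimensional constants, and $c,C$ for positive constants that may also depend on $\lambda$, $M$, and $\rho$. Up to and including \eqref{eq:weighted}, only the bound $\mu_u\geq\lambda\,dx$ is used.

\smallskip

Our first claim is that
\begin{equation}
\label{eq:L1}
\int_{B_{3/5}}\frac{dx}{H_\rho(x)}\leq C.
\end{equation}
Let $\kappa$ be the smallest eigenvalue of $D^2u$. By (F1) we have $\det D^2u\geq\lambda$ a.e., so $1/\kappa\leq\lambda^{-1}\det({\rm Id}+D^2u)$ a.e. Applying (F1) to $u+|x|^2/2$, a function also exploited in \cite{M1}, we find
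\begin{equation}
\label{eq:kappa}
\int_{B_{3/4}}\frac{dx}{\kappa}\leq\frac1\lambda\,\mu_{u+|x|^2/2}(B_{3/4})\leq\frac{|B_{L+1}|}{\lambda}.
\end{equation}
We now compare the distribution functions of $H_\rho$ and $\kappa$. Fix $h>0$, and for $x\in B_{3/5}$ put
$$
V_x:=\bigl\{z\in\overline{B_\rho}\,:\,\delta_zu(x)\leq h\bigr\}.
$$
This is a symmetric compact convex set containing the ball of radius $\min\{\rho,h/(2L)\}$ about the origin. (These sets are a functional version of the Macbeath regions of a convex body, and \eqref{eq:engulf} below is the analogue of a lemma in \cite{ELR}.) After subtracting a supporting affine function at $x$, we have $0\leq u\leq h$ on $x+V_x$. Hence
\begin{equation}
\label{eq:inside}
\delta_zu(y)\leq2h\qquad\text{for all }y\in x+\tfrac12V_x,\ z\in\tfrac12V_x.
\end{equation}
Suppose that $x+\frac12V_x$ and $x'+\frac12V_{x'}$ have a common point $y$, and let $z\in V_{x'}$. By \eqref{eq:mid}, and by \eqref{eq:inside} applied at $x'$,
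$$
\delta_{z/4}u(x)\leq\tfrac12\,\delta_{z/2}u(y)+\delta_{x-y}u(x)\leq2h.
$$
It follows that $\delta_{z/8}u(x)\leq h$. We have shown that
\begin{equation}
\label{eq:engulf}
\bigl(x+\tfrac12V_x\bigr)\cap\bigl(x'+\tfrac12V_{x'}\bigr)\neq\emptyset\quad\Longrightarrow\quad V_{x'}\subset8V_x.
\end{equation}

Let $E:=\{x\in B_{3/5}:H_\rho(x)\leq h\}$, and choose a maximal disjoint family of sets $x_i+\frac12V_i$ with $x_i\in E$ and $V_i:=V_{x_i}$. The family is finite, and its members lie in $B_{3/4}$. By maximality and \eqref{eq:engulf}, the sets $x_i+5V_i$ cover $E$. Each $V_i$ contains a vector $z$ with $|z|=\rho$. For smooth functions we have
$$
\delta_{z/2}u(y)=\frac14\int_{-1}^1(1-|s|)\,\bigl\langle D^2u(y+sz/2)z,z\bigr\rangle\,ds,
$$
and by mollification and Fatou's lemma the inequality ``$\geq$'' holds for our $u$ after integration over $y\in x_i+\frac12V_i$. When $|s|\leq1/2$, the set $x_i+\frac12V_i+sz/2$ contains $x_i+\frac14V_i$. So \eqref{eq:inside} yields
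$$
\frac{\rho^2}{8}\int_{x_i+\frac14V_i}\kappa\,dx\leq2h\,\bigl|\tfrac12V_i\bigr|.
$$
Thus $\kappa\leq2^{n+5}h/\rho^2$ on at least half of $x_i+\frac14V_i$, and summing over $i$ we obtain
$$
\bigl|\{H_\rho\leq h\}\cap B_{3/5}\bigr|\leq5^n\sum_i|V_i|\leq2\cdot20^n\,\bigl|\{\kappa\leq2^{n+5}h/\rho^2\}\cap B_{3/4}\bigr|.
$$
Integrating against $h^{-2}\,dh$ over $(0,\infty)$ and using \eqref{eq:kappa}, we get \eqref{eq:L1}.

\smallskip

Next comes the telescoping argument modeled on \cite{Fig18}. Let $x\in B_{1/2}$, let $e$ be a unit vector, and let $0<s<\tau\leq1/10$. Suppose that $\omega>0$ bounds the oscillation of the derivative of $t\mapsto u(x+te)$ on $(0,2\tau)$. We claim that
\begin{equation}
\label{eq:line}
\log^2\frac\tau s\leq\Bigl(\frac{H_\rho(x)}{2s}+2\omega\Bigr)\int_s^\tau\frac{dt}{H_{\rho/2}(x+te)}.
\end{equation}
Indeed, the difference quotient $q(t):=\bigl(u(x+te)-u(x)\bigr)/t$ has oscillation at most $\omega$ on $(0,2\tau]$, and \eqref{eq:midH} with $y=x+te$ reads
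$$
H_{\rho/2}(x+te)\leq\tfrac12H_\rho(x)+2t\bigl(q(2t)-q(t)\bigr).
$$
The dyadic increments of $q$ telescope:
$$
\int_s^\tau\frac{q(2t)-q(t)}{t}\,dt=\int_\tau^{2\tau}\frac{q(t)}{t}\,dt-\int_s^{2s}\frac{q(t)}{t}\,dt\leq\omega\log2.
$$
Consequently $\int_s^\tau H_{\rho/2}(x+te)\,t^{-2}\,dt\leq H_\rho(x)/(2s)+2\omega$. If the integral in \eqref{eq:line} is finite, the claim now follows from the Cauchy-Schwarz inequality
$$
\Bigl(\int_s^\tau\frac{dt}{t}\Bigr)^2\leq\int_s^\tau\frac{H_{\rho/2}(x+te)}{t^2}\,dt\,\int_s^\tau\frac{dt}{H_{\rho/2}(x+te)}.
$$
If it is infinite there is nothing to prove.

Let $\pi_j$ be the orthogonal projection onto $e_j^\perp$. For an open set $U\subset B_{3/5}$ define
$$
N_j^U(x'):=\int_{\{t\,:\,x'+te_j\in U\}}\frac{dt}{H_{\rho/2}(x'+te_j)},\qquad x'\in e_j^\perp.
$$
On each line parallel to $e_j$, the derivative of $u$ increases by at most $2L$ inside $B_{1/2}$. Hence the image under $\pi_j$ of the measure $\partial_{jj}u$, restricted to $B_{1/2}$, is at most $2L\,dx'$. By Fubini's theorem,
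\begin{equation}
\label{eq:slice}
\int_{B_{1/2}}N_j^U\circ\pi_j\;d(\partial_{jj}u)\leq2L\int_U\frac{dx}{H_{\rho/2}}.
\end{equation}
Take $U=B_{3/5}$. If $x\in B_{1/2}$ and $H_\rho(x)<1/10$, we apply \eqref{eq:line} with $e=e_j$, $\tau=1/10$, $\omega=2L$, and let $s$ decrease to $H_\rho(x)$. This gives
$$
\log^2\Bigl(2+\frac1{H_\rho(x)}\Bigr)\leq C\bigl(1+N_j^U(\pi_jx)\bigr),
$$
a bound that is trivially true also when $H_\rho(x)\geq1/10$. We integrate it against $\partial_{jj}u$ and sum over $j$. By \eqref{eq:slice} and \eqref{eq:L1}, the latter with $\rho/2$ in place of $\rho$,
\begin{equation}
\label{eq:weighted}
\int_{B_{1/2}}\log^2\Bigl(2+\frac1{H_\rho}\Bigr)\,d(\Delta u)\leq C.
\end{equation}
In particular, the measure $\Delta u$ gives no mass to $\{H_\rho=0\}\cap B_{1/2}$.

\smallskip

To deduce \eqref{eq:main} we take $\rho=\rho_0$ and allow the constants to depend on $\Lambda$. We need to bound $D^2u$ where $H_\rho$ is not small, and a polynomial loss will do no harm. Let $x\in B_{1/2}$ and $0<h\leq1$ satisfy $H_\rho(x)\geq2h$. We first construct a section of $u$ centered at $x$, in the sense of \cite{Caf92}. Put $B:=B_{2n\rho}(x)\subset B_{3/5}$, and for $p\in\R^n$ let
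$$
\ell_p(y):=u(x)+h+\langle p,y-x\rangle,\qquad S_p:=\{y\in B:u(y)<\ell_p(y)\},\qquad J(p):=\int_B(\ell_p-u)_+\,dy.
$$
The set $\{u=\ell_p\}\cap B$ lies in the boundary of the convex set $S_p$, so it is negligible. Therefore $J$ is differentiable, with $\nabla J(p)=\int_{S_p}(y-x)\,dy$. Since $J$ is coercive, it has a minimum point $p$, and for this $p$ the set $S:=S_p$ has its barycenter at $x$. By a classical property of barycenters of convex sets,
\begin{equation}
\label{eq:bary}
x-S\subset n(S-x).
\end{equation}
If $S$ contained a point at distance at least $n\rho$ from $x$, then by \eqref{eq:bary} it would contain $x\pm z$ for some $z$ with $|z|=\rho$. This would give $\delta_zu(x)<2h$, which is excluded. Hence $S\subset B_{n\rho}(x)$, and so $u=\ell_p$ on $\partial S$.

The function $u-\ell_p$ has an interior minimum in $S$, so $|p|\leq L$. As it equals $-h$ at $x$ and is $2L$-Lipschitz, $S$ contains $B_{h/(2L)}(x)$. By \eqref{eq:bary} and John's lemma for the symmetric set $(S-x)\cap(x-S)$, there is a positive definite matrix $T$ with
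$$
TB_1\subset S-x\subset n^{3/2}\,TB_1.
$$
The eigenvalues of $T$ lie in $[ch,1]$. We apply (F3) to $w(\xi):=(\det T)^{-2/n}(u-\ell_p)(x+T\xi)$. Since $|D^2u(x+T\xi)|\leq Ch^{-2}|D^2w(\xi)|$, we find that
$$
u\in W^{2,1+\varepsilon}\bigl(B_{ch/2}(x)\bigr),\qquad\int_{B_{ch/2}(x)}|D^2u|^{1+\varepsilon}\,dy\leq Ch^{-4}.
$$
Thus the Hessian measure of $u$ is absolutely continuous on $\{H_\rho>0\}\cap B_{1/2}$. By \eqref{eq:weighted} it gives no mass to the rest of $B_{1/2}$, so $u\in W^{2,1}(B_{1/2})$.

Now let $A_0:=\{H_\rho\geq1\}\cap B_{1/2}$ and $A_k:=\{2^{-k}\leq H_\rho<2^{1-k}\}\cap B_{1/2}$ for $k\geq1$. Covering $A_k$ by $C2^{nk}$ of the balls above, with $h=2^{-k-1}$, we get
$$
\int_{A_k}|D^2u|^{1+\varepsilon}\,dx\leq C\,2^{(n+4)k}.
$$
Distinguishing whether or not $t\leq2^{2(n+5)k/\varepsilon}$, one checks that
$$
t\log^2(2+t)\leq C(k+1)^2\,t+C\,2^{-(n+5)k}\,t^{1+\varepsilon}\qquad\text{for all }t\geq0,\ k\geq0.
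$$
On $A_k$ we have $k+1\leq C\log(2+1/H_\rho)$. Summing over $k$, we conclude that
$$
\int_{B_{1/2}}|D^2u|\log^2\bigl(2+|D^2u|\bigr)\,dx\leq C\int_{B_{1/2}}\log^2\Bigl(2+\frac1{H_\rho}\Bigr)\,d(\Delta u)+C\sum_{k\geq0}2^{-k}.
$$
Together with \eqref{eq:weighted}, this establishes \eqref{eq:main}.

\medskip

It remains to treat (a), (b), and (c).

\smallskip

$\bullet$ {\it Proof of (a).} Here we assume only that $\mu_u\geq\lambda\,dx$. The statement is local, and the class of $\HH^{n-1,2}$-null sets is invariant under similarities. So it suffices to show that, for each $0<\rho\leq\rho_0/2$, the compact set
$$
Z:=\{x\in\overline{B_{1/4}}\,:\,H_{2\rho}(x)=0\}
$$
is $\HH^{n-1,2}$-null. Let $U$ be open with $Z\subset U\subset B_{1/2}$, and consider on $B_{1/2}$ the measure
$$
\nu:=\frac{\mathbf 1_U}{H_{\rho/2}}\,dx+\sum_{j=1}^n\bigl(N_j^U\circ\pi_j\bigr)\,\partial_{jj}u.
$$
By \eqref{eq:slice}, its total mass is at most $(1+2nL)\int_Udx/H_{\rho/2}$. By \eqref{eq:L1} we have $|Z|=0$, and this mass can be made arbitrarily small by shrinking $U$. In view of Vitali's covering lemma, it is then enough to prove that
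\begin{equation}
\label{eq:density}
\limsup_{r\to0}\frac{\nu(B_r(x))}{r^{n-1}\log^2(1/r)}\geq c_n\qquad\text{for every }x\in Z.
\end{equation}

Fix $x\in Z$, and let $\omega(r)$ be the diameter of $\partial u(B_r(x))$. It is positive, since $\mu_u\geq\lambda\,dx$. Take $r\leq4^{-4}$ so small that $B_{\sqrt r}(x)\subset U$. For $y\in B_r(x)$, \eqref{eq:midH} gives
$$
H_{\rho/2}(y)\leq H_\rho(y)\leq\delta_{y-x}u(y)\leq r\,\omega(2r).
$$
Apply \eqref{eq:line} at the point $y$, with $e=e_j$, $s=r$, and $\tau=\sqrt r/4$. The segment from $y$ to $y+2\tau e_j$ stays in $B_{\sqrt r}(x)$, and $\log(\tau/s)\geq\frac14\log(1/r)$. Therefore
$$
N_j^U(\pi_jy)\geq\frac{\log^2(1/r)}{48\,\omega(\sqrt r)}\qquad\text{for all }y\in B_r(x),\ j=1,\dots,n.
$$
Next, let $\tilde u\geq0$ be $u$ minus a supporting affine function at $x$. Using in turn the divergence theorem with convexity along rays, subharmonicity, and the gradient bound for convex functions, we have
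$$
\Delta u\bigl(B_r(x)\bigr)\geq\frac1r\int_{\partial B_r(x)}\tilde u\,d\HH^{n-1}\geq c_nr^{n-2}\sup_{B_{r/2}(x)}\tilde u\geq c_nr^{n-1}\omega(r/4).
$$
Combining the last three displays,
\begin{equation}
\label{eq:nu}
\nu\bigl(B_r(x)\bigr)\geq c_nr^{n-1}\Bigl(\frac1{\omega(2r)}+\frac{\omega(r/4)}{\omega(\sqrt r)}\,\log^2\frac1r\Bigr).
\end{equation}
If $\omega(r/4)\geq\omega(\sqrt r)/8$ for arbitrarily small $r$, then \eqref{eq:density} follows from the second term. Otherwise $\omega(t^2/4)<\omega(t)/8$ for all $t\leq t_0$, for some small $t_0>0$. Setting $t_{i+1}:=t_i^2/4$, we get $\omega(t_i)\leq8^{-i}\omega(t_0)$ and $\log(4/t_i)=2^i\log(4/t_0)$. Hence $1/\omega(t_i)\geq\log^2(2/t_i)$ for large $i$, and \eqref{eq:density} follows from the first term in \eqref{eq:nu} with $r=t_i/2$.

\smallskip

$\bullet$ {\it Proof of (b).} We first let $n=3$. As in \cite{M1}, the examples solve a Dirichlet problem with data of the form $A(v(x_1)+|x_2|)$. What is new is the barrier, which shares the available slope in the $x_2$ direction among many dyadic scales.

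Let $\psi\in L^1_{\rm loc}(\R)$ be nonnegative, let $v\in C^1(\R)$ satisfy $v''=\psi$, and let $A>0$. By (F2) we can solve
\begin{equation}
\label{eq:Dir}
\det D^2u=1\quad\text{in }B_1\subset\R^3,\qquad u=A\bigl(v(x_1)+|x_2|\bigr)\quad\text{on }\partial B_1.
\end{equation}
Convexity along the lines parallel to $e_3$ shows that
\begin{equation}
\label{eq:upper}
u(x_1,0,x_3)\leq A\,v(x_1).
\end{equation}
Suppose that $|z|\leq1/2$, and that the numbers $1\leq\beta_0\leq\dots\leq\beta_K$ and $\sigma$ satisfy
\begin{equation}
\label{eq:beta}
\psi\geq\beta_k\ \text{ a.e. on }[z-2^{-k},z+2^{-k}]\quad(0\leq k\leq K),\qquad\sum_{k=0}^K\beta_k^{-1/2}\leq\sigma.
\end{equation}
We claim that there is an absolute constant $C_0$ such that, if $A\geq C_0(1+\sigma)$, then
\begin{equation}
\label{eq:lower}
u(z,x_2,x_3)\geq A\,v(z)+|x_2|-C_0\,4^{-K}\beta_K\qquad\text{whenever }(z,x_2,x_3)\in B_1.
\end{equation}

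To see this, consider on $\R^3$ the convex $C^{1,1}$ functions
$$
W(X):=\sqrt{1+(|X|-2)_+^2}-1,\qquad W_*(X):=\sqrt{1+|X|^2}.
$$
For some absolute $c_0>0$ we have $D^2W\geq c_0\,{\rm Id}$ on $\{3\leq|X|\leq12\}$ and $D^2W_*\geq c_0\,{\rm Id}$ on $\{|X|\leq3\}$. Write $\xi:=x_1-z$ and set
$$
a_k:=2^{-k},\qquad b_k:=a_k^2\beta_k^{3/2},\qquad h_k:=a_k^2\beta_k,\qquad X_k:=\Bigl(\frac{\xi}{a_k},\frac{x_2}{b_k},x_3\Bigr),
$$
$$
w(x):=\sum_{k=0}^Kh_kW(X_k)+h_KW_*(X_K).
$$
For $x\in B_1$ we have $|X_0|<3$ and $|X_{k+1}|\leq4|X_k|$. So either $|X_K|<3$, or $3\leq|X_k|\leq12$ for some $k\leq K$. All the terms of $w$ are convex and $h_k^3=(a_kb_k)^2$, so in both cases $\det D^2w\geq c_0^3$ wherever $w$ is twice differentiable.

For an upper bound on $w$, note that $|X_k|\leq|\xi|/a_k+|x_2|/b_k+1$ on $\overline{B_1}$. Hence
$$
h_kW(X_k)\leq a_k\beta_k(|\xi|-a_k)_++\beta_k^{-1/2}|x_2|,
$$
and $h_KW_*(X_K)$ is at most $3h_K$ plus the same expression with $k=K$. Let $\ell$ be the tangent line of $v$ at $z$. Splitting the integral in Taylor's formula over the intervals $(a_k/2,a_k]$ and using \eqref{eq:beta}, we get
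$$
v(x_1)-\ell(x_1)=\int_0^{|\xi|}(|\xi|-s)\,\psi\bigl(z+s\,{\rm sign}\,\xi\bigr)\,ds\geq\frac12\sum_{k=0}^Ka_k\beta_k(|\xi|-a_k)_+.
$$
It follows that
$$
0\leq w\leq3h_K+4\bigl(v(x_1)-\ell(x_1)\bigr)+2\sigma|x_2|\qquad\text{on }\overline{B_1}.
$$
Let $C_1:=\max\{1,1/c_0\}$ and $C_0:=4C_1$. The convex function
$$
\underline u:=A\,\ell(x_1)+|x_2|+C_1(w-3h_K)
$$
satisfies $\mu_{\underline u}\geq dx$ by (F1), and it lies below $A(v(x_1)+|x_2|)$ when $A\geq C_0(1+\sigma)$. By (F2) we have $u\geq\underline u$, which gives \eqref{eq:lower}.

Now let $\Phi$ be as in the statement. Choose positive integers $K_i\to\infty$ such that $\Phi(2^{K_i/2})\geq4^iK_i^2$ for $i\geq1$. Put
$$
\eta_i:=2^{-i}K_i^{-2},\qquad\psi(t):=2|t|^{-1/2}+\sum_{i\geq1}K_i^2\,\mathbf 1_{[-2\eta_i,2\eta_i]}(t).
$$
Then $\psi\in L^1_{\rm loc}(\R)$. Let $u$ solve \eqref{eq:Dir} with $A=10C_0$.

Fix $i$ and $|z|\leq\eta_i$. We check \eqref{eq:beta} with $K=K_i$, $\beta_k=\min\{K_i^2,2^{k/2}\}$, and $\sigma=9$. If $|t-z|\leq2^{-k}$, then either $|t|\leq2\eta_i$, in which case $\psi(t)\geq K_i^2$, or $|t|\leq2|t-z|\leq2^{1-k}$, in which case $\psi(t)\geq2^{k/2}$. Also,
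$$
\sum_{k=0}^{K_i}\beta_k^{-1/2}\leq\frac{K_i+1}{K_i}+\sum_{k\geq0}2^{-k/4}\leq9.
$$
So \eqref{eq:lower} applies, and $4^{-K_i}\beta_{K_i}\leq2^{-K_i}$.

Given $R\in(0,1/2]$, set $r_i:=2C_02^{-K_i}$. For large $i$, the box $[-\eta_i,\eta_i]\times[-r_i,r_i]\times[-R/2,R/2]$ lies in $B_R$. By \eqref{eq:upper} and \eqref{eq:lower},
$$
\delta_{r_ie_2}u(z,0,x_3)\geq2r_i-2C_02^{-K_i}=r_i\qquad\text{for }|z|\leq\eta_i,\ |x_3|\leq R/2.
$$
We already know that $u\in W^{2,1}(B_{1/2})$, so $\int_{-r_i}^{r_i}\partial_{22}u(z,x_2,x_3)\,dx_2\geq1$ for a.e. such $(z,x_3)$. The points where $\partial_{22}u\leq1/(4r_i)$ contribute at most $1/2$ to this integral, and $1/(4r_i)\geq2^{K_i/2}$ for large $i$. Therefore
$$
\int_{B_R}|D^2u|\,\Phi\bigl(|D^2u|\bigr)\,dx\geq R\,\eta_i\,\Phi(2^{K_i/2})\geq2^iR
$$
for all large $i$, and the integral is infinite. For $n>3$ we take the function
\begin{equation}
\label{eq:product}
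u(x_1,x_2,x_3)+\tfrac12\bigl(x_4^2+\dots+x_n^2\bigr),
\end{equation}
whose Monge-Amp\`ere measure is again the Lebesgue measure.

\smallskip

$\bullet$ {\it Proof of (c).} Fix $\gamma'\in(2,\gamma)$ and let $l_j:=2^{-j}(j+1)^{-\gamma}$, so that $l_0=1$ and $2l_{j+1}<l_j$. Starting from $[-1/2,1/2]$, replace each interval of length $l_j$ by its two end subintervals of length $l_{j+1}$. Let $\mathcal C$ be the resulting Cantor set, and let $m$ be the probability measure on $\mathcal C$ that gives mass $2^{-j}$ to each interval of generation $j$. If $l_{j+1}\leq r<l_j$ with $j\geq1$, an interval of length $2r$ meets at most four intervals of generation $j$. Hence
\begin{equation}
\label{eq:Frostman}
m\bigl([t-r,t+r]\bigr)\leq4\cdot2^{-j}\leq C_\gamma\,r\log^\gamma(1/r)\qquad\text{for all }t\in\R.
\end{equation}
Let $d(t):={\rm dist}(t,\mathcal C)$ and
$$
\psi(t):=\bigl(1+\log_2^+(1/d(t))\bigr)^{\gamma'}.
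$$
We have $|\{d\leq l_j\}|\leq3(j+1)^{-\gamma}$, and $\psi\leq C_\gamma(j+1)^{\gamma'}$ on $\{d>l_{j+1}\}$. Since $\sum_j(j+1)^{\gamma'-1-\gamma}<\infty$, a summation by parts shows that $\psi\in L^1_{\rm loc}(\R)$.

For every $z\in\mathcal C$ and every $K$, condition \eqref{eq:beta} holds with $\beta_k=(k+1)^{\gamma'}$ and $\sigma=\sum_{k\geq0}(k+1)^{-\gamma'/2}$, which is finite because $\gamma'>2$. Let $u$ solve \eqref{eq:Dir} with $A=C_0(1+\sigma)$. Letting $K\to\infty$ in \eqref{eq:lower} and comparing with \eqref{eq:upper}, we obtain
$$
u(z,0,x_3)=A\,v(z)\qquad\text{for all }z\in\mathcal C,\ |x_3|\leq1/2.
$$
Thus the singular set of $u$, or of the function \eqref{eq:product} if $n>3$, contains $\mathcal C\times\{0\}\times B'$, where $B'$ is the open ball of radius $1/2$ in $\R^{n-2}$. This set carries the product of $m$ with the Lebesgue measure on $B'$. By \eqref{eq:Frostman}, the product measure gives mass at most $C_{n,\gamma}\,r^{n-1}\log^\gamma(1/r)$ to any ball of small radius $r$. Hence the singular set has positive $\HH^{n-1,\gamma}$ measure.
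\end{proof}

\end{document}
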